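\documentclass[a4paper]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\voln}{\lambda_n}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\bigtriangleup}
\newcommand{\calF}{\mathcal F}
\newcommand{\calI}{\mathcal I}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Symmetrization and the porous medium equation]{Steiner symmetrization\\ and the porous medium equation}
\author{Claude}
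\date{Autonomous unpublished manuscript}

\begin{abstract}
When a set is Steiner symmetrized along slowly turning directions, the lengths of its chords evolve by the porous medium equation with exponent $3$. For Schwarz symmetrization in codimension $k$ the exponent is $1+2/k$. We determine all scaling limits of these processes for small angles. If successive angles are at most $\de$, the symmetrals of a bounded set of finite perimeter stay within $O(\de^{1/7})$ of a solution of the equation \emph{forever}, with a constant that depends neither on the directions nor on the dimension. Up to this error, this identifies the limit shapes whose existence was proved by Bianchi, Burchard, Gronchi and Vol\v ci\v c.

In the other direction, the classical symmetrization inequalities become monotonicity formulas for the porous medium equation.
\end{abstract}
\maketitle

\section{Introduction}

A proof by Steiner symmetrization moves a set towards a ball in a sequence of jumps, and compares the values of a functional before and after each jump. Much is known about when the ball is reached. Random directions lead to it~\cite{Mani,BF}, well-chosen ones lead to it quickly~\cite{Klartag}, and the sequences that are universal for convex bodies are also universal for compact sets~\cite{BGG}. Far less is known about the path taken by the symmetrals, or about limits that are not balls.

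Bianchi, Burchard, Gronchi and Vol\v ci\v c~\cite{BBGV} considered directions whose successive angles $\al_m$ are square summable. They proved that the symmetrals of a compact set converge after suitable rotations, asked what the limit looks like, and showed by examples that it need not be an ellipsoid. Recently Ulivelli~\cite{Ulivelli} proved that convex bodies converge in this sense along every sequence of directions. Both proofs rest on compactness and monotonicity, and neither identifies the limit.

We show that for small angles the whole path, including its limit, is described by a classical partial differential equation. In the plane, write the $m$-th symmetral as $\{|y|\le h(x)\}$ in coordinates attached to its axis, and assign to it the time $t=\frac12(\al_1^2+\dots+\al_m^2)$. The equation is
\begin{equation}\label{eq:plane}
\partial_t h=\partial_x(xh)+\tfrac13\,\partial_x^2(h^3)\,.
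\end{equation}
This is the porous medium equation $\partial_\tau u=\partial_x^2(u^3)$ in self-similar variables. Its Barenblatt profile is the semicircle. The condition $\sum\al_m^2<\infty$ says that the equation is run for a finite time only.

There are two main results, valid in every dimension and also for Schwarz symmetrization. Theorem~\ref{thm:limit} determines all scaling limits: they solve an anisotropic version of \eqref{eq:plane}, and depend on the directions only through a matrix-valued quadratic variation. Theorem~\ref{thm:main} bounds the distance between the symmetrals and a solution of the equation, uniformly in the number of steps and in the dimension. It assumes nothing about the directions except that the angles are small. In particular, the equation may be degenerate, and its solution need not tend to a ball.

We have not found this connection in the literature, but it has relatives in numerical analysis. Moving a subgraph and then rearranging its vertical sections is the idea of Brenier's transport-collapse scheme for conservation laws~\cite{Brenier}, and degenerate parabolic equations are known to arise as diffusive limits of kinetic models~\cite{BGN}. We compare two evolutions by doubling the variables, as in the work of Kuznetsov~\cite{Kuz} and of Chen and Perthame~\cite{CP}. Error bounds obtained in this way normally depend on the time horizon. For finite difference schemes in $\R^d$, for instance, the bound in~\cite{KRS} holds on bounded time intervals and has exponent $2/(19+d)$.

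Three difficulties have to be overcome. The sets are not smooth, so that a single step cannot be expanded in powers of the angle. The errors of infinitely many steps must have a small sum. Finally there are resonances: a regular polygon can survive all the symmetrizations, while the equation rounds it. Riesz's rearrangement inequality deals with the first difficulty, by moving the expansion from the set to a smooth kernel. For the second, we charge every error to the drop in the moment of inertia. For the third, we use a kernel that is a polynomial, and therefore does not see the resonant frequencies.

The theorems are stated in Section~\ref{sec:main}. Section~\ref{sec:lemmas} contains four lemmas, and Section~\ref{sec:proof} the proofs. In Section~\ref{sec:shapes} we apply the theory of the porous medium equation to symmetrization. We obtain convergence in Hausdorff distance, a description of the planar limit shapes as unions of ellipses, a limit theorem for random walks of directions, and an exact rate of convergence at the borderline of square summability. Section~\ref{sec:monotone} goes the other way. Functionals that improve under Steiner symmetrization are monotone along the equation. One consequence is a nonlinear counterpart of the theorem of Nakamura and Tsuji~\cite{NT} on the volume product under heat flow.

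\section{Main Results}\label{sec:main}

Write $\R^n=\R^d\times\R^k$ with $d,k\ge1$, denote its points by $z=(x,y)$, and set $H=\R^d\times\{o\}$. Let $\voln$ be Lebesgue measure, $B_r$ the closed centered ball of radius $r$, and $\kappa$ the volume of the unit ball of $\R^k$. Sets are bounded and measurable. We identify sets that differ by a null set, except when discussing Hausdorff distance or polar sets. The centered ball with the measure of $K$ is $K^*$, and
\[
\calI(K)=\int_K|z|^2\,dz
\]
is the moment of inertia.

Given a $d$-dimensional subspace $H'$, the \emph{symmetral} $\calS_{H'}K$ is obtained by replacing each section of $K$ orthogonal to $H'$ with the $k$-dimensional ball of the same measure centered on $H'$. This is Steiner symmetrization if $k=1$, and Schwarz symmetrization otherwise. For compact sets we use closed balls, and a non-empty section of measure zero becomes a point. We abbreviate $\calS=\calS_H$, and call $K$ \emph{symmetric} if $\calS K=K$. Up to a null set, a symmetric set has the form
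\[
[h]=\{(x,y):|y|<h(x)\}\,,
\]
and we call $\rho=h^k$ its \emph{density}.

Symmetrization preserves measure, inclusions and convexity, and it increases neither $\calI(K)$ nor $\voln(K\De L)$. For compact sets, $\calS K+B_r\subset\calS(K+B_r)$. If $G\ge0$ is integrable and radially nonincreasing, then Riesz's inequality~\cite[Theorem 3.7]{LL}, applied to each pair of sections, gives
\begin{equation}\label{eq:riesz}
\int_{\calS L}G*1_{\calS K}\ \ge\ \int_L G*1_K\,.
\end{equation}

As in~\cite{BBGV}, we follow the symmetrals in a moving frame. For a $k\times d$ matrix $a$, with operator norm $\|a\|$, let $Q_a$ be the exponential of the skew-symmetric map $(x,y)\mapsto(-a^Ty,ax)$. It rotates mutually orthogonal planes by the singular values of $a$. Its generator acts on functions by
\[
X=X_a=ax\cdot\nabla_y-a^Ty\cdot\nabla_x\,.
\]
Set $\calT_a=\calS Q_a$. Now let $(H_m)$ be a sequence of $d$-dimensional subspaces with $H_0=H$, and let $\al_m<\pi/2$ be the largest principal angle between $H_{m-1}$ and $H_m$. For $k=1$, this is the angle between two successive directions. Starting from $\calR_0=\Id$, choose $a_m$ with $\|a_m\|=\al_m$ such that $\calR_m=Q_{a_m}\calR_{m-1}$ maps $H_m$ to $H$. The \emph{rotated symmetrals} of $K$ are
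\begin{equation}\label{eq:Km}
K_m=\calR_m\calS_{H_m}\dots\calS_{H_1}K=\calT_{a_m}\dots\calT_{a_1}K\,.
\end{equation}
We always start from a symmetric set $K_0=K$; any set becomes symmetric after one step. Throughout, we write
\[
A_m=\tfrac12\,a_m^Ta_m\,.
\]

A formal computation shows what to expect.

\begin{example}[One step in the plane]
Let $d=k=1$, and rotate $[h]$ by a small angle $\al$. Where $h$ is smooth and positive, the upper boundary becomes the graph of a function $g(\cdot,\al)$ that satisfies $\partial_\al g=x+g\,\partial_xg$. The lower boundary becomes the graph of $-g(\cdot,-\al)$. Since $\partial_\al^2g=\partial_x(g\,\partial_\al g)$, the symmetral has the profile
\[
\tfrac12\bigl(g(\cdot,\al)+g(\cdot,-\al)\bigr)
=h+\tfrac{\al^2}2\,\partial_x\bigl(xh+h^2\partial_xh\bigr)+O(\al^4)\,.
\]
This is a time step of length $\al^2/2$ for \eqref{eq:plane}.\hfill$\Box$
\end{example}

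In general, let $A$ be a bounded measurable function on $[0,T]$ whose values are symmetric positive semidefinite $d\times d$ matrices, and consider the equation
\begin{equation}\label{eq:pme}
\partial_t\rho=\dv\Bigl(A(t)\bigl(x\rho+\tfrac1{k+2}\nabla\rho^{1+2/k}\bigr)\Bigr)\,.
\end{equation}
A \emph{solution} is a uniformly bounded family of symmetric sets $L_t=[h_t]$, continuous in symmetric difference, whose densities satisfy \eqref{eq:pme} in the sense of distributions. This means that for all $\phi\in C^\infty(\R^d)$ and $t\le T$,
\begin{equation}\label{eq:weak}
\int_{L_t}\phi-\int_{L_0}\phi=\int_0^t\tr\bigl(A(s)M_\phi(L_s)\bigr)\,ds\,,
\end{equation}
where
\[
M_\phi([h])=\kappa\int_{\R^d}\Bigl(\frac{h^{k+2}}{k+2}\,D^2\phi-h^k\,x\otimes\nabla\phi\Bigr)dx\,.
\]

For each $\nu\ge1$, let $(a_j^\nu)_{j\ge1}$ be a sequence of matrices, and let $m_\nu$ be a nondecreasing integer-valued function on $[0,T]$ with $m_\nu(0)=0$. We say that this family \emph{approximates} $A$ if, as $\nu\to\infty$,
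\begin{equation}\label{eq:approx}
\sup_j\|a_j^\nu\|\to0\qquad\text{and}\qquad
\sum_{j\le m_\nu(t)}A_j^\nu\to\int_0^tA(s)\,ds\quad\text{for all }t\le T\,.
\end{equation}
Every $A$ is approximated by some family, because its integral over a short interval is a sum of $d$ matrices of the form $\frac12a^Ta$. Conversely, suppose that the steps tend to zero and that $\sum_j\tr A_j^\nu>T$. If time is measured by the partial sums of this series, then \eqref{eq:approx} holds along a subsequence for some $A$, by Helly's selection theorem. The following theorem therefore describes all scaling limits.

\begin{theorem}\label{thm:limit}
For every $A$ and every symmetric set $K$, there is a solution $(L_t)$ of \eqref{eq:pme} with $L_0=K$ such that the rotated symmetrals along every family that approximates $A$ satisfy
\[
\lim_{\nu\to\infty}\ \sup_{t\le T}\ \voln\bigl(K^\nu_{m_\nu(t)}\De L_t\bigr)=0\,.
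\]
If $A$ is constant, then no other solution starts at $K$.
\end{theorem}

For constant $A$, let $\Phi_AK$ be the solution at time $1$, so that $L_t=\Phi_{tA}K$. By Theorem~\ref{thm:limit}, the map $\Phi_A$ preserves measure and inclusions, commutes with dilations, and does not increase symmetric differences. We write $\Phi_t$ for $\Phi_{t\Id}$.

The second theorem concerns a single sequence of subspaces, over its entire length.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K\subset B_R$ be a symmetric set of finite perimeter, and let $(H_m)$ be any sequence of subspaces as above with $\al_m\le\de$ for all $m$. Then
\begin{equation}\label{eq:main}
\sup_{m\ge1}\ \voln\bigl(K_m\De\Phi_{A_m}\dots\Phi_{A_1}K\bigr)\le C\,R\Per(K)\,\de^{1/7}\,.
\end{equation}
For an arbitrary symmetric set $K$, the left-hand side tends to zero with $\de$, uniformly over all such sequences.
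\end{theorem}

The set $\Phi_{A_m}\dots\Phi_{A_1}K$ is the value at time $m$ of the solution of \eqref{eq:pme} with $A(t)=A_j$ for $j-1<t\le j$. If $d=1$, and in particular in the plane, it is simply $\Phi_{t_m}K$ with
\[
t_m=\tfrac12\sum_{j\le m}\al_j^2\,.
\]
Thus the planar limit shape of~\cite[Theorem 2.2]{BBGV} lies within $CR\Per(K)\de^{1/7}$ of $\Phi_{t_\infty}K$. Up to this error, it depends on the directions through one number.

\begin{example}[Balls]\label{ex:balls}
For $p\in H$, the density of the ball $p+B_r$ satisfies $x\rho+\frac1{k+2}\nabla\rho^{1+2/k}=p\rho$. Hence $\Phi_A(p+B_r)=e^{-A}p+B_r$. In particular, centered balls are stationary.\hfill$\Box$
\end{example}

\begin{example}[Resonance]\label{ex:polygon}
Let $K$ be a regular $q$-gon inscribed in the unit circle and symmetric about $H$, and let $a_m=\de=\pi/q$. Every $K_m$ is a rotated copy of $K$, whereas $\Phi_{t_m}K$ converges to $K^*$ by \eqref{eq:entropy} below. Since $\lambda_2(K\De K^*)$ is of order $\de^2$, the exponent in \eqref{eq:main} cannot exceed $2$. We do not expect $1/7$ to be optimal.\hfill$\Box$
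\end{example}

\section{Some lemmas}\label{sec:lemmas}

In this section and the next, we assume by scaling that $K\subset B_1$. The letter $C$ denotes absolute constants. For an integer $N\ge n+3$, let $G$ be the probability density on $\R^n$ proportional to $(1-|z|^2/4)_+^N$, and set
\[
\calJ(K,L)=\int_LG*1_K\,,\qquad
\omega(K)=\|1_K-G*1_K\|_1=2\bigl(\voln(K)-\calJ(K,K)\bigr)\,.
\]
For each $K$, we have $\omega(K)\to0$ as $N\to\infty$. By \eqref{eq:riesz},
\begin{equation}\label{eq:omega}
\omega(\calT_aK)\le\omega(K)\,.
\end{equation}
For $F\subset B_1$, the function $G*1_F$ is of class $C^3$ and agrees on $B_1$ with a polynomial of degree at most $2N$. If $F$ is symmetric, it is a nonincreasing function of $|y|$ for each $x$, since convolution preserves radially nonincreasing functions on $\R^k$.

The first lemma shows that $G$ has width $N^{-1/2}$ in each direction, regardless of the dimension.

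\begin{lemma}\label{lem:kernel}
For every unit vector $e$ and $j=1,2,3$, we have $\|(e\cdot\nabla)^jG\|_1\le CN^{j/2}$. Moreover, $\omega(K)\le CN^{-1/2}\Per(K)$.
\end{lemma}

\begin{proof}
Put $w=(1-|z|^2/4)_+$. The $j$-th derivative of $w^N$ along $e$ is bounded by a sum of terms $CN^i|z\cdot e|^{2i-j}w^{N-i}$ with $j/2\le i\le j$. Since $\int w^{l-1}=(1+\frac n{2l})\int w^l$, we have $\int w^{N-i}\le C\int w^N$. Under the probability density proportional to $w^{N-i}$, the variable $s=z\cdot e$ has density proportional to $(1-s^2/4)_+^{N-i+(n-1)/2}$. Its absolute moment of order $l\le3$ is therefore at most $CN^{-l/2}$. This proves the first claim, and also that $\int|z\cdot e|\,G\le CN^{-1/2}$. For the second claim, integrate against $G(z)$ the inequality $\voln(K\De(K+z))\le\int_{\partial^*K}|z\cdot e_K|$, where $e_K$ is the unit normal on the reduced boundary.
\end{proof}

Next, the drop in the moment of inertia controls the effect of a symmetrization in a weak norm. We use the convention $\hat f(\xi)=\int e^{-iz\cdot\xi}f(z)\,dz$.

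\begin{lemma}\label{lem:drop}
For every set $F$, the function $f=1_{\calS F}-1_F$ satisfies
\[
(2\pi)^{-n}\int_{\R^n}|\xi|^{-2}|\hat f(\xi)|^2\,d\xi\le\calI(F)-\calI(\calS F)\,.
\]
\end{lemma}

\begin{proof}
Let $P_t$ be the heat semigroup in the variable $y$. Riesz's inequality on each section gives $\langle P_t1_F,1_F\rangle\le\langle P_t1_{\calS F},1_{\calS F}\rangle$, and hence $\langle P_tf,f\rangle\le2\langle P_t1_{\calS F},f\rangle$. The function $U=\int_0^\tau P_t1_{\calS F}\,dt$ is radial in $y$, with $\Delta_yU\ge-1$. Thus $2U+|y|^2$ is radial and subharmonic in $y$, and so is nondecreasing in $|y|$. It follows that $\langle 2U+|y|^2,f\rangle\le0$, and
\[
\int_0^\tau\langle P_tf,f\rangle\,dt\le-\langle|y|^2,f\rangle=\calI(F)-\calI(\calS F)\,.
\]
Let $\tau\to\infty$ and apply Plancherel's theorem. This proves the claim even with $\xi$ replaced by its $y$-component in the weight.
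\end{proof}

The third lemma produces solutions of \eqref{eq:pme} together with a velocity field, which is formally $v=x+h\nabla h$. For a function $c=c(x)$ with values in $\R^k$, write $\partial_c=c\cdot\nabla_y$. Identity \eqref{eq:shear} below says that an infinitesimal rotation acts on a solution like a translation of each section.

\begin{lemma}\label{lem:limit}
Consider a family that approximates $A$. Along a subsequence, the sets $K^\nu_{m_\nu(t)}$ converge, uniformly in $t$, to a solution $L_t=[h_t]$ with $L_0=K$. There is a measurable field $v=v(x,t)\in\R^d$ with
\begin{equation}\label{eq:energy}
\|v\|_A^2:=\int_0^T\!\!\int_{L_t}2Av\cdot v\ \le\ \calI(L_0)-\calI(L_T)
\end{equation}
such that the following holds for almost every $t$. If the rows of $a$ lie in the range of $A(t)$ and $c=av$, then
\begin{equation}\label{eq:grad}
a\nabla h^{k+2}=(k+2)\,h^k\,(c-ax)
\end{equation}
in the sense of distributions, and every polynomial $\phi$ on $\R^n$ satisfies
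\begin{equation}\label{eq:shear}
\int_{L_t}X_a\phi=\int_{L_t}\partial_c\phi\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\calO$ be the closure, in symmetric difference, of the collection of sets obtained from $K$ by finitely many maps $\calT_a$. By \eqref{eq:omega}, each $1_F$ with $F\in\calO$ lies within $\omega(K)$ of $G*1_F$, and the latter functions form a precompact subset of $L^1$. Since $N$ is arbitrary, $\calO$ is compact. The integrals of the monomials in $x$ separate symmetric sets, and so define the topology of $\calO$.

Let $\phi=\phi(x)$ be smooth. Symmetrization does not change its integral over a set, and $X\phi$ is odd in $y$. Since $\int_{|y|<h}y\otimes y\,dy=\frac{\kappa h^{k+2}}{k+2}\Id$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\int_{\calT_aF}\phi=\int_F\phi\circ Q_a=\int_F\phi+\tr\bigl(\tfrac12a^Ta\,M_\phi(F)\bigr)+O(\|a\|^3)\,,
\end{equation}
uniformly for $F\in\calO$. We drop the superscript $\nu$. By monotonicity, the convergence in \eqref{eq:approx} is uniform in $t$, and $\|a_j\|^2\le2\tr A_j$. Hence $\int_{K_j}\phi$ varies by at most $O(t-s)+o(1)$ as $j$ ranges over $m_\nu(s)\le j\le m_\nu(t)$. The Arzel\`a--Ascoli argument yields a subsequence that converges uniformly to a continuous curve $(L_t)$ in $\calO$.

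In this proof, put $t_j=\inf\{t:m_\nu(t)\ge j\}$. For every continuous matrix-valued function $M$ on $\calO\times[0,T]$,
\begin{equation}\label{eq:sums}
\sum_{m_\nu(s)<j\le m_\nu(t)}\tr\bigl(A_jM(K_{j-1},t_j)\bigr)\ \longrightarrow\ \int_s^t\tr\bigl(A(r)M(L_r,r)\bigr)\,dr\,,
\end{equation}
and the same holds with $K_j$ in place of $K_{j-1}$. To see this, divide $[s,t]$ into short intervals, on each of which $M(K_{j-1},t_j)$ is nearly constant, and apply \eqref{eq:approx}. Summing \eqref{eq:taylor} now gives \eqref{eq:weak}.

To construct $v$, let $\zeta(x,t)\in\R^d$ be smooth and put $\phi_j=y\cdot a_j\zeta(x,t_j)$. If a section has measure $\sigma$ and centroid $\beta\in\R^k$, then symmetrization lowers its moment of inertia by at least $\sigma|\beta|^2$. By the Cauchy--Schwarz inequality, with sums over $j\le m_\nu(T)$,
\[
\Bigl|\sum_j\int_{Q_{a_j}K_{j-1}}\phi_j\Bigr|^2
\le\bigl(\calI(K)-\calI(K_{m_\nu(T)})\bigr)\sum_j\int_{K_j}|a_j\zeta(x,t_j)|^2\,.
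\]
Since $\phi_j$ is odd in $y$, the $j$-th integral on the left equals $\int_{K_{j-1}}X_{a_j}\phi_j+O(\|a_j\|^3)$. By \eqref{eq:sums}, the sum of these integrals converges to
\[
\Lambda(\zeta)=2\kappa\int_0^T\!\!\int_{\R^d}\Bigl(h^kAx\cdot\zeta-\frac{h^{k+2}}{k+2}\dv(A\zeta)\Bigr)dx\,dt\,,
\]
and $\Lambda(\zeta)^2\le(\calI(L_0)-\calI(L_T))\|\zeta\|_A^2$. Therefore $\Lambda(\zeta)=\int_0^T\!\int_{L_t}2Av\cdot\zeta$ for a field $v$ that satisfies \eqref{eq:energy}. This means that $A\nabla h^{k+2}=(k+2)h^kA(v-x)$ for almost every $t$, which implies \eqref{eq:grad}.

It suffices to check \eqref{eq:shear} for $\phi=f(x)P(y)$ with $P$ homogeneous of degree $l$. For $l=0$ both sides vanish. For $l\ge1$, put $b=\int_{|y|<1}yP\,dy$. Then
\[
\int_{|y|<h}yP\,dy=h^{k+l+1}b\,,\qquad\int_{|y|<h}\nabla P\,dy=(k+l+1)\,h^{k+l-1}b\,.
\]
So \eqref{eq:shear} follows from the identity $a\nabla h^{k+l+1}=(k+l+1)h^{k+l-1}(c-ax)$. This in turn follows from \eqref{eq:grad} by the chain rule, because $h^{k+l+1}$ is a $C^1$ function of $h^{k+2}$.
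\end{proof}

The last lemma treats constant coefficients. Its two parts adapt arguments of Brezis and Crandall~\cite{BC} and of Alt and Luckhaus~\cite{AL}.

\begin{lemma}\label{lem:constant}
Let $A$ be constant.
\begin{enumerate}
\item[(i)] Two solutions with the same initial set coincide.
\item[(ii)] Let $A=\frac12a^Ta$, and let $L_t$ and $c=av$ be as in Lemma~\ref{lem:limit}. If the polynomial $\phi$ is radial in $y$, then $\int_{L_t}\phi$ is absolutely continuous in $t$, and
\begin{equation}\label{eq:chain}
\frac d{dt}\int_{L_t}\phi=\frac12\int_{L_t}\bigl(\partial_cX\phi-\partial_c^2\phi\bigr)\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we may assume that $A\ne0$. Given two solutions $[h]$ and $[\tilde h]$, put $f=h^k-\tilde h^k$ and $g=(h^{k+2}-\tilde h^{k+2})/(k+2)$. These functions are bounded and have bounded support, and $fg\ge0$. With $q=A\xi\cdot\xi$, their Fourier transforms in $x$ satisfy $\partial_t\hat f=-A\xi\cdot\nabla\hat f-q\hat g$. For $\sigma>0$, let $E_\sigma=\int|\hat f|^2/(q+\sigma)\,d\xi$. The field $A\xi/(q+\sigma)$ is bounded and Lipschitz, and its divergence is at most $\tr A/(q+\sigma)$. Integrating by parts and using $\int\hat g\,\overline{\hat f}\ge0$, we find
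\[
E_\sigma'\le(\tr A)\,E_\sigma+2\int\frac\sigma{q+\sigma}\,|\hat f|\,|\hat g|\,d\xi\,.
\]
The last term is bounded and tends to zero with $\sigma$, since $q>0$ almost everywhere. By Gronwall's lemma, $E_\sigma(t)\to0$. As $E_\sigma\ge E_1$ for $\sigma\le1$, we conclude that $f=0$.

For (ii), write $\phi=g(x,|y|^2)$ with a polynomial $g=g(x,p)$. Then $X\phi=y\cdot(2g_p\,ax-a\nabla_xg)$ and $\partial_c\phi=2g_p\,y\cdot c$. By the divergence theorem,
\begin{equation}\label{eq:section}
\int_{|y|<h}\partial_c^2\phi\,dy=2\kappa h^kg_p|c|^2,\qquad
\int_{|y|<h}\partial_cX\phi\,dy=\kappa h^kc\cdot(2g_p\,ax-a\nabla_xg)\,,
\end{equation}
where the derivatives of $g$ are taken at $(x,h^2)$. So we must show, for $t_0<t_1<T$, that
\begin{equation}\label{eq:chain2}
\int_{L_{t_1}}\phi-\int_{L_{t_0}}\phi=-\frac\kappa2\int_{t_0}^{t_1}\!\!\int\rho\,c\cdot\bigl(a\nabla_xg+2g_p(c-ax)\bigr)\,dx\,dt\,.
\end{equation}
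By adding and subtracting a multiple of $p$, we may assume that $g_p\ge0$ for $|x|\le1$ and $0\le p\le1$. Next, replace $g$ by $g(x,\beta(p))$, where $\beta$ is smooth and vanishes near $0$, and $0\le\beta'\le1$. It is enough to treat these functions: letting $\beta'\to1$ on $(0,\infty)$, we recover \eqref{eq:chain2} by \eqref{eq:energy} and dominated convergence.

Now $w_t=g(x,h_t^2)$ is a smooth function of $x$ and $h_t^{k+2}$. By \eqref{eq:grad},
\[
a\nabla w=a\nabla_xg+2g_p(c-ax)\,,
\]
which is locally square integrable in $(x,t)$. Also by \eqref{eq:grad}, the equation reads $\partial_t\rho=\frac12\dv(a^T\rho c)$ with $\rho c\in L^2$. By mollification, $w_s$ is an admissible test function for almost every $s$, and
\[
\int w_s\,(\rho_{t+\tau}-\rho_t)\,dx=-\frac12\int a\nabla w_s\cdot\int_t^{t+\tau}\rho_r\,c_r\,dr\,dx\,.
\]
Since $g_p\ge0$,
\[
\kappa\int w_t(\rho_{t+\tau}-\rho_t)\le\int_{L_{t+\tau}}\phi-\int_{L_t}\phi\le\kappa\int w_{t+\tau}(\rho_{t+\tau}-\rho_t)\,.
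\]
Divide by $\tau$, integrate over $t_0<t<t_1$, and let $\tau\to0$. The middle term tends to the left-hand side of \eqref{eq:chain2}. Both outer terms tend to the right-hand side, by the continuity of translations in $L^2$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:limit} and~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $(L_t)$ and $(\tilde L_t)$ be two limits provided by Lemma~\ref{lem:limit}, with velocities $v$ and $\tilde v$. They may come from different families that approximate $A$. In view of Lemmas~\ref{lem:limit} and~\ref{lem:constant}(i), we only need to show that they agree.

Let $L,F\subset B_1$ be symmetric, let $\psi=G*1_F$, and let $b=a\zeta$, where $\zeta(x)\in\R^d$ is a polynomial field. Since $\psi$ is nonincreasing in $|y|$,
\[
\int_{\calT_aL}\psi\ge\int_{Q_aL}\psi(x,y-b)=\int_L\psi+\calM_a(L,F,\zeta)+O(\|a\|^3)\,,
\]
where
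\[
\calM_a(L,F,\zeta)=\int_L\bigl(\tfrac12X^2\psi-X\partial_b\psi+\tfrac12\partial_b^2\psi\bigr)\,.
\]
The first-order terms have dropped out because they are odd in $y$. The expression $\calM_a$ is quadratic in $a$, and it does not change when $a$ is multiplied on the left by an orthogonal matrix. Hence it is a linear function of $a^Ta$, with coefficients that are continuous in $L$, $F$ and $\zeta$.

Choose bounded measurable $k\times d$ matrices $a^1(t),\dots,a^d(t)$ with $A=\frac12\sum_i(a^i)^Ta^i$. Their rows lie in the range of $A$. If $\zeta$ is a polynomial in $(x,t)$, then \eqref{eq:sums} gives
\[
\calJ(L_t,F)-\calJ(L_s,F)\ge\int_s^t\sum_i\calM_{a^i}(L_r,F,\zeta)\,dr\,,
\]
and similarly for $\tilde L$ with a field $\tilde\zeta$. Take a partition of $[0,t]$, and on each of its intervals advance first $L$ and then $\tilde L$, keeping the other set fixed. As the mesh tends to zero, we obtain
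\begin{equation}\label{eq:double}
\calJ(L_t,\tilde L_t)-\calJ(K,K)\ge\int_0^t\sum_i\bigl(\calM_{a^i}(L_r,\tilde L_r,\zeta)+\calM_{a^i}(\tilde L_r,L_r,\tilde\zeta)\bigr)\,dr\,.
\end{equation}

For $a=a^i(r)$, put $c=av$ and $\tilde c=a\tilde v$. By \eqref{eq:shear},
\[
\calM_a(L_r,\tilde L_r,\zeta)=\int_{L_r}\bigl(\tfrac12\partial_cX\psi-\partial_c\partial_b\psi+\tfrac12\partial_b^2\psi\bigr)\,,\qquad\psi=G*1_{\tilde L_r}\,.
\]
Polynomial fields are dense for the seminorm \eqref{eq:energy}, because $A$ is bounded. Letting $\zeta\to v$, we may replace this term in \eqref{eq:double} by $\frac12\int_{L_r}(\partial_cX\psi-\partial_c^2\psi)$. The other term is treated in the same way. Since $G(z-z')$ is invariant under simultaneous rotations of $z$ and $z'$, identity \eqref{eq:shear} in the variable $z'$ gives
\[
X\psi(z)=\int_{\tilde L_r}\tilde c(x')\cdot\nabla_yG(z-z')\,dz'\qquad(z\in B_1)\,.
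\]
The two terms therefore add up to
\[
-\frac12\int_{L_r}\int_{\tilde L_r}D_y^2G(z-z')\bigl(c(x)-\tilde c(x'),\,c(x)-\tilde c(x')\bigr)\,dz'\,dz\,.
\]
This is nonnegative. Indeed, for fixed $x$ and $x'$, the integral of $G(x-x',y-y'+\beta)$ over two centered balls is largest at $\beta=0$, so that its Hessian there is negative semidefinite. We have shown that $\calJ(L_t,\tilde L_t)\ge\calJ(K,K)$. Letting $N\to\infty$ gives $\voln(L_t\cap\tilde L_t)\ge\voln(K)$, and hence $L_t=\tilde L_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The main task is an estimate for a single step. Let $K,L\subset B_1$ be symmetric sets, let $0<\al=\|a\|\le N^{-5/2}$ and $A=\frac12a^Ta$, and set $K'=\calT_aK$ and $L'=\Phi_AL$. We claim that
\begin{equation}\label{eq:key}
\calJ(K',L')\ge\calJ(K,L)-C\eta\,\bigl(\calI(K)-\calI(K')+\calI(L)-\calI(L')\bigr)\,,
\end{equation}
where $\eta=\al^{1/2}N^{5/4}$. Put $\mu=\al^{1/2}N^{-1/4}$, and note that
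\[
\mu N^{3/2}=\al N/\mu=\eta\,,\qquad\al N^2\le\eta\,,\qquad2N\al\le1\,.
\]
Let $E=(\calI(K)-\calI(K'))^{1/2}$, and define
\[
\psi=G*1_K\,,\qquad\tilde\psi=G*1_{Q_aK}=\psi\circ Q_{-a}\,,\qquad\psi'=G*1_{K'}\,.
\]
By Lemma~\ref{lem:kernel} and polarization, their derivatives of order $j\le3$, viewed as multilinear forms, have norm at most $CN^{j/2}$. It follows that on $B_1$,
\begin{equation}\label{eq:sup}
|\nabla X\psi|\le C\al N\,,\qquad\|D^2\tilde\psi-D^2\psi\|\le C\al N^{3/2}\le C\eta\,.
\end{equation}

\emph{Step 1: Bounds in terms of $E$.} For $j=1,2$, consider on the polynomials of degree at most $2N$ the Hilbert seminorm $\|\phi\|_{(j)}=\|D^j\phi\|_{L^2(B_1)}$, where $D^j\phi$ carries its Euclidean norm. By Plancherel's theorem and Lemmas~\ref{lem:drop} and~\ref{lem:kernel},
\[
\|\psi'-\tilde\psi\|_{(j)}\le E\,\sup_\xi|\xi|^{j+1}|\hat G(\xi)|\le CN^{(j+1)/2}E\,.
\]
On $B_1$ we have $\tilde\psi=e^{-X}\psi$. The map $y\mapsto-y$ fixes $\psi'$ and exchanges $e^{-X}\psi$ with $e^X\psi$. Hence $\|(\sinh X)\psi\|_{(j)}$ obeys the same bound.

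The monomials in complex linear coordinates that diagonalize the generator of $Q_a$ are eigenvectors of $X$. Those of degree at most $2N$ have eigenvalues $i\theta$ with $|\theta|\le2N\al\le1$. Distinct eigenspaces are orthogonal for both seminorms, since these are rotation invariant. For such $\theta$ we have $|e^{-i\theta}-1|\le|\theta|\le2|\sin\theta|$, and therefore
\begin{equation}\label{eq:first}
\|X\psi\|_{(j)}+\|\psi'-\psi\|_{(j)}\le CN^{(j+1)/2}E\,.
\end{equation}
This is where resonances are excluded. Expanding the exponential, we can write
\begin{equation}\label{eq:expand}
\tilde\psi=\psi-X\psi+r_1=\psi+X\bigl(-\psi+\tfrac12X\psi+r_2\bigr)\,,
\end{equation}
with polynomials $r_1,r_2$ that satisfy $\|r_i\|_{(1)}\le\|X^2\psi\|_{(1)}$. Since $X$ has norm at most $2N\al$, we get from \eqref{eq:first}
\begin{equation}\label{eq:second}
\|r_1\|_{(1)}+\|r_2\|_{(1)}+\|X(\psi'-\psi)\|_{(1)}\le C\al N^2E\le C\eta E\,.
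\end{equation}

\emph{Step 2: The symmetrization.} Let $L_s=\Phi_{sA}L$ for $0\le s\le1$, let $c=av$ be given by Lemma~\ref{lem:limit}, and put $E_s^2=\int_{L_s}|c|^2$. By \eqref{eq:energy},
\begin{equation}\label{eq:Es}
\int_0^1E_s^2\,ds\le\calI(L)-\calI(L')\,.
\end{equation}
Fix $s$ such that $E_s<\infty$ and \eqref{eq:shear} holds. As we have no pointwise bound on $c$, we truncate it: set $b=c$ where $|c|\le\mu$, and $b=0$ elsewhere. If each section of $L_s$ is translated by $b(x)$, the resulting set has symmetral $L_s$. Apply \eqref{eq:riesz} to this set and to $Q_aK$. Together with Taylor's formula and \eqref{eq:sup}, this gives
\[
\int_{L_s}\psi'\ge\int_{L_s}\tilde\psi(x,y+b)
\ge\int_{L_s}\bigl(\tilde\psi+\partial_b\tilde\psi+\tfrac12\partial_b^2\psi\bigr)-C\eta E_s^2\,.
\]
Here we have used that $N^{3/2}|b|^3\le\eta|c|^2$. The functions $\partial_b\psi$ and $\partial_c\psi$ are odd in $y$. By \eqref{eq:expand}, \eqref{eq:shear} and \eqref{eq:second},
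\begin{align*}
\int_{L_s}(\tilde\psi-\psi)&=\int_{L_s}\partial_c\bigl(\tfrac12X\psi+r_2\bigr)\ge\tfrac12\int_{L_s}\partial_cX\psi-C\eta EE_s\,,\\
\int_{L_s}\partial_b\tilde\psi&=\int_{L_s}\partial_b(-X\psi+r_1)\ge-\int_{L_s}\partial_bX\psi-C\eta EE_s\,.
\end{align*}
Altogether,
\begin{equation}\label{eq:partK}
\int_{L_s}(\psi'-\psi)\ge\int_{L_s}\bigl(\tfrac12\partial_cX\psi-\partial_bX\psi+\tfrac12\partial_b^2\psi\bigr)-C\eta(E^2+E_s^2)\,.
\end{equation}

\emph{Step 3: The equation.} Let $\psi_s=(1-s)\psi+s\psi'$. This function is nonincreasing in $|y|$, so by \eqref{eq:section} the integral of $\partial_c^2\psi_s$ over each section of $L_s$ is nonpositive. Discarding the sections where $|c|>\mu$, we obtain
\begin{equation}\label{eq:partL}
\begin{aligned}
\tfrac12\int_{L_s}\bigl(\partial_cX\psi_s-\partial_c^2\psi_s\bigr)
&\ge\tfrac12\int_{L_s}\bigl(\partial_cX\psi_s-\partial_b^2\psi_s\bigr)\\
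&\ge\tfrac12\int_{L_s}\bigl(\partial_cX\psi-\partial_b^2\psi\bigr)-C\eta EE_s\,.
\end{aligned}
\end{equation}
In the second line, the cost of replacing $\psi_s$ by $\psi$ is at most
\[
E_s\|X(\psi'-\psi)\|_{(1)}+\mu E_s\|\psi'-\psi\|_{(2)}\,,
\]
which we have estimated by \eqref{eq:second} and \eqref{eq:first}.

By \eqref{eq:chain}, the left-hand sides of \eqref{eq:partK} and \eqref{eq:partL} add up to the derivative of $\int_{L_s}\psi_s$. On the right, the terms with $\partial_b^2\psi$ cancel. Hence, for almost every $s$,
\[
\frac d{ds}\int_{L_s}\psi_s\ge\int_{L_s}\partial_{c-b}X\psi-C\eta(E^2+E_s^2)\,.
\]
Since $|c-b|\le|c|^2/\mu$, the remaining integral is at least $-C\eta E_s^2$ by \eqref{eq:sup}. Integrating over $s$ and using \eqref{eq:Es} proves \eqref{eq:key}.

\emph{Step 4: Summation.} We return to the setting of the theorem, with $R=1$, and write $V=\voln(K)$ and $F_m=\Phi_{A_m}\dots\Phi_{A_1}K$. Suppose that $\de\le N^{-5/2}$. The errors in \eqref{eq:key} telescope, and $\calI(K)\le V$. Thus
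\[
\calJ(K_m,F_m)\ge\calJ(K,K)-C\de^{1/2}N^{5/4}V=V-\tfrac12\omega(K)-C\de^{1/2}N^{5/4}V
\]
for all $m$. On the other hand, $\calJ(K_m,F_m)\le\voln(K_m\cap F_m)+\frac12\omega(K_m)$. With \eqref{eq:omega}, it follows that
\begin{equation}\label{eq:final}
\voln(K_m\De F_m)\le2\,\omega(K)+C\de^{1/2}N^{5/4}V\,.
\end{equation}
Letting first $\de\to0$ and then $N\to\infty$ proves the claim for arbitrary symmetric sets.

If $K$ has finite perimeter, then $nV\le\Per(K)$ by the divergence theorem. For $\de^{-2/7}\ge n+3$, choose $N=\lfloor\de^{-2/7}\rfloor$. Then \eqref{eq:main} follows from \eqref{eq:final} and Lemma~\ref{lem:kernel}. For $\de^{-2/7}<n+3$, it follows from the trivial bound $2V\le2\Per(K)/n\le3\Per(K)\de^{1/7}$.
\end{proof}

\section{Limit shapes and rates of convergence}\label{sec:shapes}

For $A=\Id$, the substitution
\begin{equation}\label{eq:subst}
\rho(x,t)=e^{dt}u\bigl(e^tx,\tau(t)\bigr)\,,\qquad\tau(t)=\frac{k\,(e^{2nt/k}-1)}{2n(k+2)}\,,
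\end{equation}
turns \eqref{eq:pme} into the porous medium equation $\partial_\tau u=\Delta u^{1+2/k}$ on $\R^d$. By Lemma~\ref{lem:constant}(i), $\Phi_tK=[h_t]$ corresponds to the usual weak solution with nonnegative, bounded, compactly supported data. We need four known properties of such solutions; see~\cite{Vazquez} for the general theory.

(a) A uniformly bounded family of solutions is equicontinuous on compact subsets of $\{\tau>0\}$~\cite{DF}. We take $h_t$ to be continuous for $t>0$, so that $[h_t]$ is open.

(b) The Aronson--B\'enilan inequality~\cite{AB} holds. In our variables it reads
\[
\Delta(h_t^2)\ge-\frac{2d}{1-e^{-2nt/k}}\,.
\]
It implies that the sets $\{u(\cdot,\tau)>0\}$ increase with $\tau>0$.

(c) There is $\varepsilon_0=\varepsilon_0(d,k)>0$ with the following property. Let $W$ be a ball of radius $r$, and suppose that $u(\cdot,\tau_0)=0$ on $W$ and $u\le M$ on $W\times[\tau_0,\tau_1]$. If $M^{2/k}(\tau_1-\tau_0)\le\varepsilon_0r^2$, then $u(\cdot,\tau_1)=0$ on the concentric ball of radius $r/2$. This is the usual local comparison with the explicit solutions proportional to $(|x-x_1|^2/(\tau_2-\tau))^{k/2}$.

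(d) The moment of inertia is a constant multiple of the free energy of the equation, whose decay was established in~\cite{CT,Otto}:
\begin{equation}\label{eq:entropy}
\calI(\Phi_tK)-\calI(K^*)\le e^{-2t}\bigl(\calI(K)-\calI(K^*)\bigr)\,.
\end{equation}
If $F^*=B_r$, then $\calI(F)-\calI(F^*)=\int_{F\De B_r}\bigl||z|^2-r^2\bigr|\,dz$. Hence $\Phi_tK$ converges to $K^*$ in symmetric difference.

Hausdorff distance also sees parts of a set that have measure zero. The next theorem accounts for them.

\begin{theorem}[Convergence in Hausdorff distance]\label{thm:hausdorff}
Let $K$ be a non-empty compact symmetric set, and consider a family that approximates $A=\Id$. For $0<t\le T$, the sets $K^\nu_{m_\nu(t)}$ converge in Hausdorff distance to
\begin{equation}\label{eq:shape}
\overline{[h_t]}\ \cup\ e^{-t}(K\cap H)\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $\Psi_\nu$ be the composition of the maps $\calT_{a_j^\nu}$ with $j\le m_\nu(t)$. By Theorem~\ref{thm:limit}, each point of the open set $[h_t]$ is a limit of points of $\Psi_\nu K$. For $p\in K\cap H$, the set $\Psi_\nu\{p\}$ consists of a point $p_\nu\in\Psi_\nu K$, and $\Psi_\nu(p+B_1)=p_\nu+B_1$. By Example~\ref{ex:balls}, $p_\nu\to e^{-t}p$.

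Conversely, let $z=(x,y)$ be a limit of points of $\Psi_\nu K$ along a subsequence. For $0<r<1$, write $\Phi_t(K+B_r)=[h^r_t]$, and let $u^r$ correspond to this solution under \eqref{eq:subst}. Since $\Psi_\nu K+B_r\subset\Psi_\nu(K+B_r)$, the set $[h_t^r]$ contains almost all of $z+B_r$. By continuity,
\begin{equation}\label{eq:hr}
h_t^r(x)\ge|y|+r\,.
\end{equation}
As $r\to0$, we have $u^r\to u$ in $L^1$ at each time, and by (a) locally uniformly for $\tau>0$. Thus $|y|\le h_t(x)$. If $x$ lies in the support of $h_t$, then $z\in\overline{[h_t]}$.

Otherwise $y=0$, and we must show that $e^tz\in K$. Suppose not. Since $K\cap H$ is the projection of $K$ onto $H$, there is a closed ball $W$ about $e^tx$ on which $u^r(\cdot,0)=0$ for small $r$, and on which $u(\cdot,\tau(t))=0$. By (b), $u=0$ on $W\times(0,\tau(t)]$. By (c), $u^r$ vanishes on the ball of half the radius at some time $\tau_0\in(0,\tau(t))$ independent of $r$. On $W\times[\tau_0,\tau(t)]$, the functions $u^r$ tend to zero uniformly. A second application of (c) gives $h_t^r(x)=0$ for small $r$, contradicting \eqref{eq:hr}.
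\end{proof}

In the plane, the limit shape need not be an ellipse~\cite[Example 2.3]{BBGV}. For small angles, however, it is close to a set built from ellipses of one known shape.

\begin{theorem}[Limit shapes in the plane]
Let $K\subset\R^2$ be a non-empty compact symmetric set, let $0<\gamma<1$, and put $t=\log(1/\gamma)$. For a sequence of directions with $\sum\al_m^2<\infty$, let $L$ be the Hausdorff limit of the rotated symmetrals, which exists by~\cite[Theorem 2.2]{BBGV}. As $\sup_m\al_m\to0$ and $\prod_m\cos\al_m\to\gamma$, the set $L$ converges in Hausdorff distance to \eqref{eq:shape}. The set $[h_t]$ is a union of open ellipses of eccentricity $\gamma^2$ whose minor axes lie on $H$.
\end{theorem}

\begin{proof}
The assumptions imply that $\frac12\sum\al_m^2\to t$. Truncate each sequence so late that the remainder of this series and the Hausdorff distance from $K_m$ to $L$ both tend to zero. The truncated sequences approximate $A=1$ on $[0,t]$, and Theorem~\ref{thm:hausdorff} applies. By (b), the function $h_t^2+x^2/(1-\gamma^4)$ is convex. Hence $h_t^2$ is the supremum of parabolas $s-(x-x_0)^2/(1-\gamma^4)$, and $[h_t]$ is the union of the corresponding sets $\{y^2+(x-x_0)^2/(1-\gamma^4)<s\}$.
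\end{proof}

In higher dimensions, the isotropic equation arises from random directions.

\begin{theorem}[Random walks]
Let $k=1$, and let the directions perform a random walk on $S^{n-1}$ that starts at the normal of $H$ and takes geodesic steps of length $\de$ in uniformly chosen tangent directions. Then, for every symmetric set $K$,
\[
\sup_{m\ge1}\ \voln\bigl(K_m\De\Phi_{m\de^2/(2d)}K\bigr)\longrightarrow0
\]
in probability as $\de\to0$.
\end{theorem}

\begin{proof}
We may write $a_m=\de\theta_m$, where the $\theta_m$ are independent, uniformly distributed unit row vectors that do not depend on $\de$. By the strong law of large numbers, this family almost surely approximates $A=\Id$ on every interval $[0,T]$, with $m_\de(t)=\lfloor2dt/\de^2\rfloor$. Theorem~\ref{thm:limit} gives the claim up to time $T$. After that time, neither evolution increases its distance from $K^*$, and $\voln(\Phi_TK\De K^*)$ is small for large $T$ by (d).
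\end{proof}

The error bound also yields exact rates of convergence.

\begin{theorem}[The borderline case]\label{thm:rate}
Let $n=2$ and $\al_m=\vartheta m^{-1/2}$, where $0<\vartheta\le1/4$. Every symmetric set $K$ of finite perimeter and positive area satisfies
\[
\lambda_2(K_m\De K^*)=O\bigl(m^{-\vartheta^2/2}\bigr)\,.
\]
If the centroid of $K$ is not the origin, a lower bound of the same order holds.
\end{theorem}

\begin{proof}
The numbers $D_m=\calI(K_m)-\calI(K^*)$ decrease, and $2t_m=\vartheta^2\log m+O(1)$. Apply Theorem~\ref{thm:main} to $K_m$, whose perimeter is at most that of $K$, with $\de=m^{-1/2}$. Together with \eqref{eq:entropy}, this gives
\[
e^{2t_{2m}}D_{2m}\le e^{2t_m}D_m+O\bigl(m^{\vartheta^2-1/14}\bigr)\,.
\]
Since $\vartheta^2<1/14$, the errors are summable over the powers of two, and $D_m=O(m^{-\vartheta^2})$. The set where $\bigl||z|^2-r^2\bigr|<s$ has area at most $2\pi s$, so the formula in (d) gives $\lambda_2(K_m\De K^*)^2\le4\pi D_m$. For the lower bound, note that the $m$-th step multiplies the centroid by $\cos\al_m$. The product of the first $m$ factors is of order $m^{-\vartheta^2/2}$, and $|\int_{K_m}z|\le R\,\lambda_2(K_m\De K^*)$ if $K\subset B_R$.
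\end{proof}

\begin{problem}
What is the best exponent in \eqref{eq:main}? Does Theorem~\ref{thm:rate} hold for larger values of $\vartheta$?
\end{problem}

\section{Monotone quantities for the porous medium equation}\label{sec:monotone}

Continuous Steiner symmetrization~\cite{Brock} joins a set to one of its symmetrals, and a path to the ball is usually assembled from infinitely many such pieces. The maps $\Phi_t$ form a single semigroup, generated by a differential operator, that carries every symmetric set to the ball. They inherit the inequalities that can be proved by Steiner symmetrization.

To a nonnegative solution $u$ of $\partial_\tau u=\Delta u^{1+2/k}$ on $\R^d$ with bounded, compactly supported data, we associate the sets
\[
U_\tau=\{(x,y)\in\R^d\times\R^k:|y|^k<u(x,\tau)\}\,.
\]

\begin{theorem}[Transfer of inequalities]\label{thm:transfer}
Consider the class of all bounded measurable sets in $\R^n$, of all convex bodies, or of all convex bodies with $K=-K$. Let $\calF$ be a rotation invariant functional on this class that does not increase under Steiner symmetrization. Assume that it is lower semicontinuous in symmetric difference on the subsets of each ball. If $K$ is a symmetric set in the class, then $\Phi_{tA}K$ stays in the class for every constant $A$, and $\calF(\Phi_{tA}K)$ is nonincreasing in $t$.

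If $\calF$ is invariant under $SL(n)$ and $U_0$ lies in the class, then $\calF(U_\tau)$ is nonincreasing in $\tau$.
\end{theorem}

\begin{proof}
There is a sequence of Steiner symmetrizations in $\R^k$ that drives every bounded measurable set to a centered ball in symmetric difference~\cite{BLL,BF}. Applied in the variable $y$, it approximates $\calS$, by dominated convergence. Each of the three classes is closed under uniformly bounded limits of sets of equal measure. Hence $\calS$ preserves the class and does not increase $\calF$. The same follows for $\calT_a$, and by Theorem~\ref{thm:limit} for $\Phi_{tA}$. By uniqueness, $\Phi_{(t+s)A}=\Phi_{sA}\Phi_{tA}$, which proves the first claim. For the second, \eqref{eq:subst} shows that $U_{\tau(t)}$ is the image of $\Phi_tU_0$ under the map $(x,y)\mapsto(e^tx,e^{-dt/k}y)$, which has determinant one.
\end{proof}

For these exponents, the preservation of convexity recovers the known fact that the square root of the pressure stays concave~\cite{DHL}. The theorem shows that the perimeter of $\Phi_tK$ decreases. For convex bodies, so do the intrinsic volumes and the first Dirichlet eigenvalue. The affine quermassintegrals, which decrease under Steiner symmetrization by a theorem of Milman and Yehudayoff~\cite{MY}, are monotone along the unscaled sets $U_\tau$. The same proof applies to functionals of several sets, such as the multiple integrals of Brascamp, Lieb and Luttinger~\cite{BLL}.

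We state one consequence in terms of $u$ alone. It uses the duality of Artstein-Avidan, Klartag and Milman~\cite{AKM}, which up to a dilation is
\[
u^\circ(\xi)=\inf_{\{x\,:\,u(x)>0\}}\frac{(1-x\cdot\xi)_+^k}{u(x)}\,.
\]
The corresponding statement for the heat equation and the Legendre transform is due to Nakamura and Tsuji~\cite{NT}. No concavity is assumed.

\begin{theorem}[The volume product]\label{thm:santalo}
Let $k\ge1$ be an integer, and let $u\ge0$ solve $\partial_\tau u=\Delta u^{1+2/k}$ on $\R^d$ with even, bounded, compactly supported, non-zero data. Then
\[
\int_{\R^d}u(x,\tau)\,dx\ \int_{\R^d}u^\circ(\xi,\tau)\,d\xi
\]
is nondecreasing for $\tau>0$.
\end{theorem}

\begin{proof}
The first factor is constant. A point $(\xi,\zeta)$ lies in the polar set $U_\tau^\circ$ if and only if $x\cdot\xi+u(x,\tau)^{1/k}|\zeta|\le1$ wherever $u(x,\tau)>0$. So the second factor equals $\voln(U_\tau^\circ)/\kappa$. Given $0<\tau_0<\tau_1$, let $V_\tau$ be the convex bodies associated with the solution that starts at time $\tau_0$ from the closed convex hull of $U_{\tau_0}$. The flow preserves inclusions and $U_{\tau_1}$ is open, so that $U_{\tau_1}\subset V_{\tau_1}$. On convex bodies with $K=-K$, the volume of the polar body is continuous and invariant under $SL(n)$, and it does not decrease under Steiner symmetrization~\cite{MP}. By Theorem~\ref{thm:transfer},
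\[
\voln(U_{\tau_1}^\circ)\ge\voln(V_{\tau_1}^\circ)\ge\voln(V_{\tau_0}^\circ)=\voln(U_{\tau_0}^\circ)\,.\qedhere
\]
\end{proof}

\begin{problem}
Does Theorem~\ref{thm:santalo} hold for every real $k>0$?
\end{problem}

\end{document}
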